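\documentclass{amsart}

\numberwithin{equation}{section}

\usepackage{amssymb}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand\F{{\mathcal F}}
\newcommand\R{{\mathbb R}}
\newcommand\ve{\varepsilon}
\newcommand\tr{\operatorname{tr}}

\begin{document}

\title{Closed geodesics of equal length on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider any Riemannian metric, of volume entropy $h$, on a closed
orientable surface of genus at least two. We prove that at most
$CLe^{3hL/4}$ free homotopy classes have minimal length $L$, and that
the minimal lengths up to $L$ take at least $e^{hL/3}/(CL^8)$ values.
The exponent $3/4$ is the one given by the Selberg trace formula in
constant curvature. We obtain it with no curvature assumption, from the
circular order at infinity. The exponents are probably not optimal, but
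they are the same for all metrics.
\end{abstract}
\maketitle

\section{Introduction}

This note is about how many closed geodesics of a surface can have the
same length. On a hyperbolic surface such multiplicities are always
unbounded \cite{R2}, and on an arithmetic surface they grow
exponentially \cite{LS}. See \cite{Bu} for the theory in constant
curvature and \cite{CKW} for the history of geodesic counting in
variable curvature.

Let $S$ be a closed connected orientable surface of genus at least two
with a smooth Riemannian metric. Let $h>0$ be its volume entropy, that
is, the exponential growth rate of the area of balls in the universal
cover. A \emph{class} will be a nontrivial free homotopy class of
oriented closed curves, and its \emph{length} the least length of a
curve in it.\footnote{In negative curvature the classes correspond to
the oriented closed geodesics, iterates included, and $h$ is the
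topological entropy of the geodesic flow.} Up to a factor $O(L)$, there
are $e^{hL}$ classes of length at most $L$ \cite{CK}. We write $m(L)$
for the number of classes of length exactly $L$, and $D(L)$ for the
number of different lengths in $[0,L]$.

In curvature $-1$ we have $h=1$, and the error term in the prime
geodesic theorem \cite{R1} gives $m(L)=O(e^{3L/4})$. We ask whether a
bound $m(L)=O(e^{\theta hL})$, with an absolute constant $\theta<1$,
holds for every metric. Coarse geometry cannot give such a bound, since
for a word metric on the same group all lengths are integers.

Our method is to cut a closed orbit into two arcs and to study its
length as a function of the pair. Here is an informal version in
constant curvature. A class of length $L$ is a product $uv$ in
$\mathrm{SL}_2(\R)$ with prescribed trace, where $u$ has length $L/4$
and $v$ has length $3L/4$. If $v$ has at most two completions $u$ with
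that trace, we record $v$. Otherwise we record three completions
$u_0,u_1,u_2$. The three linear forms $\tr(u_kv)$ and the equation
$\det v=1$ should then leave only two choices for $v$. In either case
there are about $e^{3L/4}$ possible records.

A general metric has no traces. What survives is the sign of the mixed
second difference of the length in $u$ and $v$, which can often be read
from the way the curves cross. We will see that the three completions
can be chosen so that these signs suffice to recover $v$. This leads to
the following result.

\begin{thmm}\label{th}
For every smooth Riemannian metric on $S$ there is $C>0$ such that, for
all $L\ge C$ and $\delta=e^{-CL}$,
\begin{itemize}
\item[(i)] at most $CLe^{3hL/4}$ classes have length in $[L-\delta,L]$;
\item[(ii)] at most $CL^6e^{5hL/3}$ pairs of classes of length at most
$L$ have lengths within $\delta$ of each other.
\end{itemize}
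Moreover,
\[
m(L)\le CL\,e^{3hL/4},\qquad D(L)\ge \frac{e^{hL/3}}{CL^8}.
\]
\end{thmm}

To our knowledge, the earlier bounds in variable curvature all come from
counting asymptotics. In negative curvature, Pollicott and Sharp
\cite{PS}, using the estimates of Dolgopyat \cite{Do}, obtained an error
term which implies $m(L)=O(e^{(h-\eta)L})$ and $D(L)\ge e^{\eta L}$ for
large $L$. Here $\eta>0$ is unspecified and depends on the metric; see
\cite{Wu} for a recent result of this kind in all dimensions. For
surfaces without conjugate points, the theorem of Climenhaga, Knieper
and War \cite{CKW} gives $m(L)=o(e^{hL}/L)$. Theorem \ref{th} gives a
saving which is a fixed fraction of the entropy, and it allows conjugate
points. It also controls nearly equal lengths, although the gaps between
different lengths need not have an exponential lower bound \cite{DJ}.

We do not determine the optimal exponents. Arithmetic surfaces have
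$D(L)=O(e^{L/2})$, so neither $3/4$ nor $1/3$ can be moved past $1/2$.
We expect $1/2$ to be the right value, but our argument does not reach
it. Nor do we claim an improvement in constant curvature. There (i)
matches the exponent of \cite{R1}, and (ii) corresponds to the mean
square exponent $2/3$ of \cite{CG}.

Two of the ingredients are classical. Shortening curves at a crossing
goes back to Morse \cite{Mo}; see also \cite{FHS}, the positive
cross-ratio of Otal \cite{Ot} and the smoothing property in \cite{MT}.
Counting through common completions is the method of K\H{o}v\'ari, S\'os
and Tur\'an \cite{KST}.

\section{Basic definitions}

Let $(X,d)$ be the universal cover of $S$, let $\Gamma$ be the deck
group, and fix $o\in X$. We use $C$ for positive constants which may
change from line to line. They depend only on the metric and on
auxiliary choices made once and for all.

An auxiliary hyperbolic metric on $S$ identifies $X$ with the unit disc
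and $\Gamma$ with a torsion-free cocompact Fuchsian group. The two
metrics are bi-Lipschitz equivalent, so $(X,d)$ is Gromov hyperbolic.
Its boundary $\partial X$ is a circle, on which $\Gamma$ preserves the
orientation. Each $\gamma\ne1$ has an attracting fixed point $\gamma^+$
and a repelling fixed point $\gamma^-$ in $\partial X$. Two nontrivial
elements which commute, or which share a fixed point, are powers of a
common element.

Classes correspond to nontrivial conjugacy classes of $\Gamma$, and the
length of the class of $\gamma$ is
\[
\ell(\gamma)=\min_{x\in X}d(x,\gamma x).
\]
A shortest curve in the class lifts to an \emph{axis} of $\gamma$, that
is, a unit speed geodesic $c$ with $\gamma c(t)=c(t+\ell(\gamma))$. Its
ends converge to $\gamma^\pm$. Since $S$ is an orientable surface, the
iterates of a shortest curve are shortest in their classes
\cite{Mo,FHS}:
\begin{equation}\label{eq:hom}
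\ell(\gamma^k)=k\,\ell(\gamma)\qquad(k\ge1).
\end{equation}
We will use the following bounds of Coornaert \cite{Co} and of Coornaert
and Knieper \cite{CK}, valid for large $R$:
\begin{equation}\label{eq:growth}
\#\{\gamma: d(o,\gamma o)\le R\}\le Ce^{hR},\qquad
\#\{\text{classes of length}\le R\}\ge \frac{e^{hR}}{CR}.
\end{equation}

\begin{lem}\label{lem:corner}
There is $K>0$ with the following property. Let $L\ge1$, and let
$\alpha,\beta\in\Gamma\setminus\{1\}$ have length at most $L$. Suppose
that their four fixed points are distinct and that $\alpha^\pm$ separate
$\beta^+$ from $\beta^-$. Then
\[
\ell(\alpha\beta)\le\ell(\alpha)+\ell(\beta)-e^{-KL}.
\]
\end{lem}
\begin{proof}
Choose axes $a$ of $\alpha$ and $b$ of $\beta$. Their endpoints are
linked, so they meet, say at $x=a(0)=b(0)$. Let $\vartheta\in[0,\pi]$ be
the angle between $\dot a(0)$ and $\dot b(0)$. The derivative of the
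geodesic flow grows at most exponentially, hence
\[
\rho:=\max_{|t|\le2L}d(a(t),b(t))\le e^{CL}\vartheta.
\]
Put $T=\ell(\alpha)+\ell(\beta)$. The point
$\alpha\beta x=\alpha b(\ell(\beta))$ is within $\rho$ of $a(T)$, and in
the same way $\beta\alpha x$ is within $\rho$ of $b(T)$. Thus
$d(\alpha\beta x,\beta\alpha x)\le3\rho$. As
$\alpha\beta\ne\beta\alpha$, the number $3\rho$ is at least the systole
of $S$. It follows that $\vartheta\ge e^{-CL}$.

Now follow $b$ from $\beta^{-1}x$ to $x$, and then follow $a$ to
$\alpha x=\alpha\beta(\beta^{-1}x)$. This path has length $T$ and turns
by $\vartheta$ at $x$. Fix $r>0$ smaller than the injectivity radius of
$S$. Hinge comparison with a plane of constant negative curvature gives
$d(b(-r),a(r))\le2r-\vartheta^2/C$. Cutting the corner, we obtain
$\ell(\alpha\beta)\le T-\vartheta^2/C$.
\end{proof}

\section{The ordered coding}

To exchange arcs of closed curves we need a symbolic description of the
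classes which respects the circular order in both directions of time.
The coding of Bowen and Series \cite{BS}, in the two-sided form of Adler
and Flatto \cite{AF}, provides one. It involves only the action of
$\Gamma$ on $\partial X$, so it can be used with any metric.

The coding consists of a finite directed graph, an element
$\gamma_e\in\Gamma$ for each edge $e$, and two disjoint nondegenerate
closed arcs $I_p,J_p\subset\partial X$ for each vertex $p$. A path
$w=e_1\cdots e_n$ has \emph{size} $n$, and we put
\[
\gamma_w=\gamma_{e_1}\cdots\gamma_{e_n},\qquad |w|=d(o,\gamma_wo).
\]
The following properties hold.\footnote{See \cite{AF}, and \cite{AK} for
a later account. The $I_p$ are the Markov intervals of the boundary map,
which agrees on $I_p$ with a generator $T_p$. There is an edge from $p$
to $q$, labelled $T_p^{-1}$, when $T_pI_p\supset I_q$. The rectangles
$I_p\times J_p$ tile the domain of the rectilinear map, which acts on
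them by $T_p\times T_p$. This map is a bijection up to boundaries, which
gives (P1) and (P2). Property (P3) follows from the eventual expansion
of the boundary map. Property (P4) follows from the conjugacy, given
piecewise by elements of $\Gamma$, between the rectilinear map and a
return map of the hyperbolic geodesic flow.}
\begin{itemize}
\item[{\bf (P1)}] If $e$ goes from $p$ to $q$, then
$\gamma_eI_q\subset I_p$ and $\gamma_e^{-1}J_p\subset J_q$.
\item[{\bf (P2)}] The arcs $\gamma_eI_q$ of the edges leaving a given
vertex $p$ have disjoint interiors. So do the arcs $\gamma_e^{-1}J_p$ of
the edges entering a given vertex $q$.
\item[{\bf (P3)}] Every path $w$ of size $n$ satisfies $|w|\ge n/C-C$.
\item[{\bf (P4)}] All but finitely many primitive classes contain
$\gamma_w$ for some closed path $w$.
\end{itemize}

For a closed path $w$ of positive size, (P3) applied to the powers of
$w$ shows that $\gamma_w\ne1$. We write $\ell(w)=\ell(\gamma_w)$, which
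does not change when $w$ is rotated cyclically. By (P3), the orbit of
$o$ along a path is a quasi-geodesic with uniform constants. The
stability of quasi-geodesics therefore gives
\begin{equation}\label{eq:add}
|u|+|v|-C\le|uv|\le|u|+|v|.
\end{equation}
For closed $w$ we have $\ell(w)=\lim|w^k|/k$ by \eqref{eq:hom}, and so
\begin{equation}\label{eq:closed}
|w|-C\le\ell(w)\le|w|.
\end{equation}

For a path $w$ from $p$ to $q$ set
\[
I(w)=\gamma_wI_q\subset I_p,\qquad J(w)=\gamma_w^{-1}J_p\subset J_q.
\]
If two paths start at the same vertex and neither is an initial part of
the other, their arcs $I$ have disjoint interiors. Hence, if two paths
have the same endpoints and the same group element, one of them extends
the other by a closed path with trivial element. By (P3) they are equal.
Thus \eqref{eq:growth} implies
\begin{equation}\label{eq:paths}
\#\{w:|w|\le R\}\le Ce^{hR}.
\end{equation}

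Call two paths \emph{parallel} if they have the same size, the same
initial vertex $p$ and the same final vertex $q$. Orient all arcs
counterclockwise. For distinct parallel paths $u,u'$ let $s_+(u,u')=1$
if $I(u)$ comes before $I(u')$ in $I_p$, and $s_+(u,u')=-1$ otherwise.
Define $s_-(u,u')$ in the same way from the positions of $J(u)$ and
$J(u')$ in $J_q$. Each of $s_+$ and $s_-$ is a total order on any family
of parallel paths. Since $\Gamma$ preserves the orientation, $s_+(u,u')$
depends only on the first pair of edges at which $u$ and $u'$ differ,
and $s_-(u,u')$ only on the last such pair. The product
\[
\ve(u,u')=s_+(u,u')\,s_-(u,u')
\]
is symmetric in $u$ and $u'$. The next two lemmas relate this sign to
the lengths.

\begin{lem}\label{lem:sign}
Let $a,b$ be distinct parallel closed paths.
\begin{itemize}
\item[(a)] If $\ve(a,b)=1$, then $\ell(ab)\le\ell(a)+\ell(b)$. If in
addition $\gamma_a^+\ne\gamma_b^+$ and $L\ge\max\{1,\ell(a),\ell(b)\}$,
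then $\ell(ab)\le\ell(a)+\ell(b)-e^{-KL}$.
\item[(b)] If $\ve(a,b)=-1$, then $\ell(ab)\ge\ell(a)+\ell(b)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $p$ be the base vertex. Since $\gamma_a$ maps the nondegenerate
closed arc $I_p$ into itself, $\gamma_a^+$ lies in $I_p$, and hence in
$\gamma_aI_p$. The same reasoning applies to $\gamma_a^{-1}$ and $J_p$.
So, for every closed path $a$,
\begin{equation}\label{eq:fixed}
\gamma_a^+\in I(a),\qquad\gamma_a^-\in J(a).
\end{equation}

(a) Suppose that $\gamma_a$ and $\gamma_b$ share a fixed point. As
$I_p\cap J_p=\emptyset$, they are positive powers of a common element.
Then $\gamma_a^+=\gamma_b^+$, and $\ell(ab)=\ell(a)+\ell(b)$ by
\eqref{eq:hom}. Otherwise the four fixed points are distinct. By
\eqref{eq:fixed} and $\ve(a,b)=1$, their cyclic order is
$\gamma_a^+,\gamma_b^+,\gamma_a^-,\gamma_b^-$, or the same with $a$ and
$b$ exchanged. Lemma \ref{lem:corner} applies.

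(b) For $k\ge1$ we have
$\ve(a^kb^k,b^ka^k)=s_+(a,b)s_-(b,a)=1$. By (a),
\[
\ell(a^{2k}b^{2k})=\ell(a^kb^k\,b^ka^k)\le2\,\ell(a^kb^k).
\]
Thus $\ell(a^kb^k)\le k\,\ell(ab)$ when $k$ is a power of two. On the
other hand, \eqref{eq:hom}, \eqref{eq:add} and \eqref{eq:closed} give
$\ell(a^kb^k)\ge k\ell(a)+k\ell(b)-C$. Divide by $k$ and let
$k\to\infty$.
\end{proof}

\begin{lem}\label{lem:exchange}
Let $u,u'$ be distinct parallel paths from $p$ to $q$, let $V$ be a
family of parallel paths from $q$ to $p$, and let $L\ge1$. Suppose that
all $v\in V$ satisfy
\[
\ell(uv),\ \ell(u'v)\le L,\qquad
|\ell(uv)-\ell(u'v)|\le\tfrac13e^{-KL}.
\]
Then for each $v\in V$ there are at most two $v'\in V\setminus\{v\}$
with $\ve(v,v')=\ve(u,u')$.
\end{lem}
\begin{proof}
Fix $v$. Consider first those $v'$ with $\ve(v,v')=\ve(u,u')$ for which
$s_-(v,v')=s_+(u,u')$. They also satisfy $s_+(v,v')=s_-(u,u')$, so
\[
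\begin{split}
\ve(uv,u'v')&=s_+(u,u')\,s_-(v,v')=1,\\
\ve(vu',v'u)&=s_+(v,v')\,s_-(u',u)=-1.
\end{split}
\]
The path $vu'v'u$ is a rotation of $uvu'v'$. If
$\gamma_{uv}^+\ne\gamma_{u'v'}^+$, the two parts of Lemma
\ref{lem:sign} give
\[
\ell(u'v)+\ell(uv')\le\ell(uvu'v')\le\ell(uv)+\ell(u'v')-e^{-KL},
\]
which contradicts the hypothesis. So $\gamma_{uv}^+=\gamma_{u'v'}^+$,
and by \eqref{eq:fixed} this point lies in both $I(uv)$ and $I(u'v')$.
A point belongs to at most two members of a family of nondegenerate arcs
with disjoint interiors. Hence there is at most one such $v'$.

The $v'$ with $s_-(v,v')=-s_+(u,u')$ are treated by exchanging $u$ and
$u'$.
\end{proof}

\section{The proof}

Let $L$ be large and put $\delta=\frac13e^{-2KL}$. It is enough to prove
(i) and (ii) with this $\delta$. Lemma \ref{lem:exchange} will be
applied with $2L$ in place of $L$.

\smallskip
We begin with (i). Let $\F_n$ be the set of closed paths of size $n$
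with length in $[L-\delta,L]$. It is invariant under rotation, and by
(P3) and \eqref{eq:closed} it is empty unless $n\le CL$. By (P4), all
but a bounded number of the classes to be counted are represented in
some $\F_n$. So it suffices to show that each $\F_n$ has at most
$Ce^{3hL/4}$ elements up to rotation.

View $x\in\F_n$ as an $n$-periodic sequence of edges and write
$x[i,j]=x_i\cdots x_j$. Let $0\le j-i\le n-2$. We say that $y\in\F_n$ is
an \emph{ascent of $x$ on $[i,j]$} if
\[
y_t=x_t\ \text{ for } j<t<i+n,\qquad y_i\ne x_i,\qquad y_j\ne x_j,
\]
and $s_+(x[i,j],y[i,j])=1$.

For each $i$ let $k(i)$ be the least $k\ge i$ with $|x[i,k]|\ge L/4$.
Then
\begin{equation}\label{eq:window}
|x[i,j]|\le L/4+C\qquad\text{for } i\le j\le k(i).
\end{equation}
In particular $k(i)-i\le n-3$, because $|x[i,i+n-3]|\ge L-C$ and $L$ is
large. We separate the elements of $\F_n$ into two kinds.

Suppose first that, for some $i$, the path $x$ has no ascent on any
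subinterval of $[i,k(i)]$. Let $v=x[k(i)+1,i+n-1]$. Then $x[i,k(i)]$ is
the last, in the order $s_+$, of the paths $u$ with $uv\in\F_n$. Indeed,
a later $u$ would give an ascent on the interval between its first and
last differences from $x[i,k(i)]$. So $v$ determines $x$ up to rotation.
By \eqref{eq:add} and \eqref{eq:closed} we have $|v|\le3L/4+C$. Hence
\eqref{eq:paths} bounds the number of such $x$, up to rotation, by
$Ce^{3hL/4}$.

Suppose now that every interval $[i,k(i)]$ contains the interval of an
ascent of $x$. Among all ascents of $x$ choose one, say $y$ on $[i,j]$,
with $j-i$ as small as possible. Then choose an ascent $z$ on an
interval $[i',j']\subset[i+1,k(i+1)]$. Since $j'-i'\ge j-i$, we have
\[
i<i',\qquad j<j'.
\]
Set
\[
u_0=x[i,j'],\quad u_1=y[i,j'],\quad u_2=z[i,j'],\quad
v=x[j'+1,i+n-1].
\]
The paths $u_0,u_1,u_2$ are distinct and parallel, and $u_0v$, $u_1v$,
$u_2v$ belong to $\F_n$.

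The paths $u_0$ and $u_2$ first differ at $i'$, so $s_+(u_0,u_2)=1$. The
paths $u_1$ and $u_2$ first differ at $i$, where their edges are $y_i$
and $z_i=x_i$, so $s_+(u_1,u_2)=-1$. Both pairs last differ at $j'$, and
in both cases the two edges are $x_{j'}=y_{j'}$ and $z_{j'}$. Thus
$s_-(u_0,u_2)=s_-(u_1,u_2)$, and
\begin{equation}\label{eq:mixed}
\ve(u_0,u_2)=-\ve(u_1,u_2).
\end{equation}

Let $V$ be the set of all $v'$ such that $u_0v'$, $u_1v'$ and $u_2v'$
belong to $\F_n$. By \eqref{eq:mixed}, for each $v'\in V\setminus\{v\}$
the sign $\ve(v,v')$ equals either $\ve(u_0,u_2)$ or $\ve(u_1,u_2)$. Two
applications of Lemma \ref{lem:exchange} give $\#V\le5$. So the triple
$(u_0,u_1,u_2)$ leaves at most five choices for $x$, up to rotation.

It remains to count the triples. By \eqref{eq:window} we have
$|u_0|\le L/4+C$. Then \eqref{eq:add} and \eqref{eq:closed} give
$|v|\ge3L/4-C$, and therefore $|u_1|,|u_2|\le L/4+C$. By
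\eqref{eq:paths} there are at most $Ce^{3hL/4}$ triples. This proves
(i).

\smallskip
We turn to (ii). Cover $[0,L]$ by consecutive half-open intervals $Q$ of
length $\delta$. Let $\mu(Q)$ be the number of classes with length in
$Q\cap[0,L]$. The number of pairs to be estimated is at most
$3\sum_Q\mu(Q)^2$.

By (P4), \eqref{eq:add} and \eqref{eq:closed}, all but $CL$ of these
classes are represented by a closed path $uv_1v_2$ whose three pieces
have positive size and satisfy
\begin{equation}\label{eq:thirds}
|u|,\ |v_1|,\ |v_2|\le L/3+C.
\end{equation}
The sizes and endpoints of the three pieces form the \emph{type} of the
representation. By (P3) there are at most $CL^3$ types.

Fix a type. Let $U,V_1,V_2$ be the sets of all paths with the prescribed
sizes and endpoints which satisfy \eqref{eq:thirds}. By
\eqref{eq:paths}, each of them has at most $N=Ce^{hL/3}$ elements. All
products $uv_1v_2$ have length at most $2L$. We claim that, for distinct
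$u,u'\in U$,
\begin{equation}\label{eq:chain}
\#\{v\in V_1V_2:\ |\ell(uv)-\ell(u'v)|\le\delta\}\le6N.
\end{equation}

Join two elements $v,v'$ of this set when $\ve(v,v')=\ve(u,u')$. By
Lemma \ref{lem:exchange} the resulting graph has degree at most two, so
it can be properly coloured with three colours. Within one colour the
sign $\ve$ is constant, which means that the orders $s_+$ and $s_-$ are
equal or opposite. List the elements $v=v_1v_2$ of one colour in the
order $s_+$. Along the list, $v_1$ is weakly monotone for $s_+$ and
$v_2$ is weakly monotone for $s_-$. At each step at least one of them
changes. So the list has at most $\#V_1+\#V_2\le2N$ terms, and
\eqref{eq:chain} follows.

Let $\mu_v(Q)$ be the number of $u\in U$ with $\ell(uv)\in Q$. We apply
the Cauchy--Schwarz inequality in $v$, and then separate the pairs
$u=u'$ from those covered by \eqref{eq:chain}:
\[
\sum_Q\Big(\sum_{v\in V_1V_2}\mu_v(Q)\Big)^2
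\le N^2\sum_{v}\sum_Q\mu_v(Q)^2
\le N^2\,(N^3+N^2\cdot6N)=7N^5.
\]
Adding the types and the exceptional classes by the triangle inequality,
we find
\[
\Big(\sum_Q\mu(Q)^2\Big)^{1/2}\le CL^3N^{5/2}+CL.
\]
This proves (ii).

\smallskip
The bound on $m(L)$ is contained in (i). For $D(L)$, we combine
\eqref{eq:growth}, the Cauchy--Schwarz inequality and (ii):
\[
\Big(\frac{e^{hL}}{CL}\Big)^2\le\Big(\sum_{t\le L}m(t)\Big)^2
\le D(L)\sum_{t\le L}m(t)^2\le D(L)\cdot CL^6e^{5hL/3}.
\]
Theorem \ref{th} is proved.

\begin{rem}
The Riemannian structure was used only for \eqref{eq:hom} and Lemma
\ref{lem:corner}. Consider any geodesic metric on $S$, inducing its
topology, which satisfies \eqref{eq:hom} and for which
$\ell(\alpha\beta)<\ell(\alpha)+\ell(\beta)$ whenever the fixed points
of $\alpha$ and $\beta$ are linked. The same proof, with single lengths
in place of intervals, gives Theorem \ref{th} with $\delta=0$. An
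example is the Hilbert metric of a strictly convex real projective
structure on $S$, whose axes are straight lines and whose triangle
inequality is strict for non-collinear points.
\end{rem}

\end{document}
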